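\documentclass[12pt]{amsproc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\CB{{\mathcal B}}
\def\CD{{\mathcal D}}
\def\CL{{\mathcal L}}
\def\ve{\varepsilon}
\def\vt{\vartheta}

\begin{document}

\title[Subelliptic wave equations and the topological dimension]
{$L^p$ estimates for subelliptic wave equations and the topological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{42B15, 35H10, 35L05, 53C17}

\begin{abstract}
We prove that the wave equation of every sub-Laplacian on a compact surface loses at most $2|\frac1p-\frac12|+\epsilon$ derivatives in $L^p$, whatever the step, and that in each dimension $d\geq3$ the loss can be arbitrarily large. We also prove the sharp multiplier theorem for a class of Grushin type operators without symmetry. On a generic almost-Riemannian surface that theorem holds if and only if there are no tangency points.
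\end{abstract}

\maketitle

\section{Introduction}

Let $u$ solve the Cauchy problem
$$\partial_t^2u=\Delta u,\qquad u(0)=0,\qquad \partial_tu(0)=f$$
on $\R^d$. Peral \cite{Pe} and Miyachi \cite{Mi} showed that, for $1<p<\infty$, the map $f\mapsto u(t)$ is bounded on $L^p$ exactly when $(d-1)|\frac1p-\frac12|\leq1$. The same range is valid on compact Riemannian manifolds \cite{SSS}. Thus for elliptic operators the dimension alone controls the loss of derivatives.

We ask whether this survives without ellipticity. Let $M$ be a compact connected manifold without boundary, of dimension $d=n+1\geq2$, with a smooth positive measure $\mu$. A \emph{sub-Laplacian} is an operator $L=\sum_jX_j^*X_j$, where the $X_j$ are finitely many smooth real vector fields satisfying H\"ormander's condition. We study the operators $\frac{\sin t\sqrt L}{\sqrt L}$ and
$$U_\alpha(t)=(1+t^2L)^{-\alpha/2}e^{it\sqrt L},$$
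along with the Mihlin--H\"ormander estimate
\begin{equation}\label{MH}
\|F(\sqrt L)\|_{p\to p}\leq C\Big(|F(0)|+\sup_{R>0}\|\chi\, F(R\,\cdot)\|_{C^s}\Big).
\end{equation}
Here $\chi$ is a smooth bump supported in $[\frac12,2]$ and equal to one near $1$. Heat kernel methods \cite{DOS} show that $U_\alpha(t)$ is bounded on $L^p$ for $\alpha>Q|\frac1p-\frac12|$, and give \eqref{MH} for $1<p<\infty$ and $s>Q/2$. Here $Q$ is the homogeneous dimension, which can be arbitrarily large even on a surface.

For the Grushin operator $G=-\Delta_x-|x|^2\partial_y^2$ on $\R^{n+1}$, $n\geq 2$, Jotsaroop and Thangavelu \cite{JT} proved that $\frac{\sin\sqrt G}{\sqrt G}$ is bounded for $|\frac1p-\frac12|<\frac1Q$, where $Q=n+2$. They expected the true range to depend on the topological dimension. Meyer \cite{Me} had proved such a result in the plane for data supported in a strip, and he expected it for many H\"ormander operators. It is known on Heisenberg, H-type and M\'etivier groups \cite{MSt,MSe,MM2}. The multiplier theorem with $s>d/2$ is known for Grushin operators \cite{MSi,MM1}, for the Grushin sphere \cite{CCM}, for $-\partial_x^2-V(x)\partial_y^2$ with a doubling single well $V$ \cite{DM}, and for the Engel group \cite{HY}, among other cases. All these works rely on a group structure or on separation of variables.

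For a general $L$, Martini, M\"uller and Nicolussi Golo \cite{MMN} proved that \eqref{MH} requires $s\geq d|\frac1p-\frac12|$, and that the wave estimate for small times requires $\alpha\geq(d-1)|\frac1p-\frac12|$. They asked whether these conditions are also sufficient. Our first two theorems determine the dimensions in which the loss is bounded in terms of $d$ alone.

\begin{thm}\label{surf}
Let $L$ be any sub-Laplacian on a compact surface. If $1\leq p\leq\infty$ and $\alpha>2|\frac1p-\frac12|$, then $U_\alpha(t)$ is bounded on $L^p(M)$, uniformly for $t$ in bounded sets. The operator $\frac{\sin t\sqrt L}{\sqrt L}$ is bounded on $L^p(M)$ for all $1<p<\infty$ and all $t$.
\end{thm}

\begin{thm}\label{three}
Let $d\geq3$ and $s>0$. Every compact manifold of dimension $d$ carries a sub-Laplacian $L$ such that, for every $t\neq0$,

(i) $U_\alpha(t)$ is unbounded on $L^p(M)$ whenever $\alpha<s|\frac1p-\frac12|$;

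(ii) $\frac{\sin t\sqrt L}{\sqrt L}$ is unbounded on $L^p(M)$ whenever $|\frac1p-\frac12|>\frac1s$.

\noindent The $X_j$ have rank at least $d-1$ everywhere. The failure occurs near one point, where the $X_j$ are polynomial and $L$ differs from $-\Delta_x-|x|^{2k}\partial_y^2$ by terms divisible by $y$.
\end{thm}

Theorem \ref{surf} is a case of a result valid in all dimensions. Call a vector field \emph{horizontal} if it is a combination of the $X_j$ with smooth coefficients. We say that $L$ is \emph{of Grushin type} if every point is the centre of a chart $\Omega=\{(x,y)\in\R^n\times\R:|x|<2,\ |y|<2\}$ in which

\smallskip
(G1) $\partial_{x_1},\dots,\partial_{x_n}$ are horizontal;

(G2) $L$ is elliptic wherever $|x|\geq1$.
\smallskip

\noindent We call $L$ \emph{tame} if the charts can be chosen so that, in addition,

\smallskip
(G3) every $[\partial_y,X_j]$ is horizontal.
\smallskip

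\noindent These conditions involve only the module of horizontal fields, so the metric and the measure are arbitrary. For example, $L$ is tame if that module is locally the module of $-\Delta_x-|x|^{2k}\partial_y^2$.

\begin{thm}\label{gru}
Let $L$ be of Grushin type.

(i) If $1\leq p\leq\infty$ and $\alpha>d|\frac1p-\frac12|$, then $U_\alpha(t)$ is bounded on $L^p(M)$, uniformly for $t$ in bounded sets. The same holds for $\frac{\sin t\sqrt L}{t\sqrt L}$ if $|\frac1p-\frac12|<\frac1d$.

(ii) If $L$ is tame, these bounds are uniform in $t\in\R$. Moreover, for every $s>d/2$, \eqref{MH} holds for $1<p<\infty$, and so does the corresponding weak type $(1,1)$ estimate.
\end{thm}

By \cite{MMN} the number $d/2$ in (ii) cannot be lowered.

Some hypothesis like tameness is needed, as almost-Riemannian surfaces show. There $L=X^*X+Y^*Y$ locally, and the horizontal fields are generated by $X$ and $Y$. Agrachev, Boscain and Sigalotti \cite{ABS} showed that, generically, each point has coordinates in which $X=\partial_x$ and $Y=c(x,y)\partial_y$, with
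$$c=e^{\phi},\qquad c=xe^{\phi},\qquad\text{or}\qquad c=(y-x^2\psi(x))e^{\phi},\quad\psi(0)\neq0.$$
We call a structure \emph{generic} if it has these normal forms. Points of the third kind are called \emph{tangency points}.

\begin{thm}\label{ars}
Let $L$ be the sub-Laplacian of a generic almost-Riemannian structure on a compact surface. Then \eqref{MH} holds for all $s>1$ and $1<p<\infty$ if and only if there is no tangency point. If there is one, \eqref{MH} requires $s\geq\frac94|\frac1p-\frac12|$.
\end{thm}

The proof of Theorem \ref{gru} uses neither eigenfunctions nor a parametrix. A wave of frequency $R$ which oscillates in $y$ at a much higher rate $N$ moves in $y$ with speed at most about $R/N$. The resulting gain in volume offsets its large $L^2$ norm. Weights in $y$ were used to this end in \cite{MM1,DM}, where they were estimated through the spectral theory of Schr\"odinger operators. We get the weighted estimate from an energy inequality for a commutator, and pass from waves to multipliers by transference \cite{CW2,Ha}. This is done in Sections 2 and 3.

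The negative results are proved in Section 4. For Theorem \ref{three} we confine a wave near a plane curve with $J$ loops, using a Witten potential \cite{Wi}. Going once around a loop translates $y$. If the $J$ translations have very different sizes, the single variable $y$ behaves like $J$ variables, much as in de Leeuw's theorems \cite{dL}. For Theorem \ref{ars} we construct a Gaussian beam (see \cite{Ra}, and \cite{Le} in the subelliptic setting) which leaves the tangency point exponentially fast.

We do not claim that the factor $d$ in Theorem \ref{gru}(i), or the number $\frac94$, is optimal. In particular the factor $d-1$ conjectured in \cite{Me,JT} for $G$ itself is not addressed here.

\section{An $L^1$ estimate for $F(\sqrt{1+L})$}

Put $A=\sqrt{1+L}$ and $\|v\|_{(k)}=\|A^kv\|_2$. Let $\varrho$ be the control distance, $B(z,r)$ its balls, and $\delta_z$ the Dirac mass at $z$. Let $\CB_r$ be the class of even Schwartz functions whose Fourier transform is supported in $[-r,r]$. Let $\CD^k$ be the space of operators that are polynomials of degree at most $k$ in the $X_j$, with smooth coefficients. We use four standard facts.

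\smallskip
(a) $|B(z,\lambda r)|\lesssim\lambda^Q|B(z,r)|$ for $\lambda\geq1$, and $|B(z,r)|\lesssim\min(r,1)^d$ \cite{NSW}.

(b) If $F\in\CB_r$, the kernel of $F(A)$ is supported in $\{\varrho\leq r\}$. This is the finite speed of propagation \cite{Si}.

(c) $\|Dv\|_2\lesssim\|v\|_{(k)}$ for $D\in\CD^k$ and $k=1,2$ \cite{RS}. By duality, $\|Dv\|_{(-k)}\lesssim\|v\|_2$ for such $D$, and $\|Dv\|_{(-2)}\lesssim\|v\|_{(-1)}$ for $D\in\CD^1$.

(d) There is $s_0$ such that, for even $\Phi$ supported in $[-4,4]$ and $R\geq1$,
\begin{gather*}
\big\|(1+R\varrho(\cdot,z))\,\Phi(\sqrt L/R)\delta_z\big\|_1\lesssim\|\Phi\|_{C^{s_0}},\\
\big\|\Phi(\sqrt L/R)(\delta_z-\delta_{z'})\big\|_1\lesssim R\varrho(z,z')\|\Phi\|_{C^{s_0}}.
\end{gather*}
These follow from the Gaussian bounds for the heat kernel and its horizontal gradient \cite{JS,DOS}.
\smallskip

In this section $L$ is of Grushin type. Our aim is the following estimate.

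\begin{thm}\label{key}
There is $\delta_0>0$ such that, for $z\in M$ and $0<\delta\leq\delta_0$, there is a probability density $a_{z,\delta}$ supported in $B(z,C\delta)$ with the following properties. If $r\geq\delta$ and $F\in\CB_r$, then

(i) $\|F(A)a_{z,\delta}\|_1\leq C(r/\delta)^{Q/2}\|F\|_\infty$;

(ii) $\|F(A)a_{z,\delta}\|_1\leq C_T(r/\delta)^{d/2}\log(2r/\delta)\|F\|_\infty$, provided $r\leq T$.

\noindent If $L$ is tame, $C_T$ does not depend on $T$.
\end{thm}

Call $\omega\in C^\infty(M)$ \emph{slow} if $(X_j\omega)V$ is horizontal for every $j$ and every smooth vector field $V$. In a chart $\Omega$ put $c_j=X_jy$ and $\psi=\theta(|x|)\theta(|y|)$. Here $0\leq\theta\leq1$, $\theta=1$ on $[0,\frac32]$ and $\theta=0$ on $[\frac74,\infty)$. By (G1), each $c_j\partial_y$ is horizontal. By (G2), near any point where $L$ is not elliptic, $\psi$ and $y\psi$ depend only on $y$. Near the other points every vector field is horizontal. Hence $\psi$ and $y\psi$, extended by zero, are slow.

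We fix finitely many charts whose parts $\{|x|<1,|y|<1\}$ cover $M$. Let $T_i$ be the corresponding fields $\psi\partial_y$. The $T_i$ and $X_j$ span $TM$. In the tame case
$$[\psi\partial_y,X_j]=\psi[\partial_y,X_j]-(X_j\psi)\partial_y$$
is horizontal. We write $\sigma=\max(1,r)$.

\begin{prop}\label{comm}
Let $\omega$ be slow, $V$ a smooth vector field, and $F\in\CB_r$ with $r\leq T$. Then
$$\|[F(A),\omega]Vg\|_2\leq C\,r\sigma\,\|F\|_\infty\|g\|_{(1)}.$$
If $L$ is tame, $C$ does not depend on $T$.
\end{prop}

We first deduce Theorem \ref{key} from this proposition. We may take $\|F\|_\infty=1$. Let $z=(x_0,y_0)$ in one of the fixed charts, with $|x_0|,|y_0|<1$. Write $c=(c_j)$ and
$$\beta=\max_{|x-x_0|\leq\delta}|c(x,y_0)|,\qquad H=\delta\beta.$$
H\"ormander's condition forces $\beta>0$, and
\begin{equation}\label{cbound}
|c(x,y)|\leq\beta+C|y-y_0|\qquad\text{for }|x-x_0|\leq\delta.
\end{equation}

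Consider the box $\{|x-x_0|\leq\delta,\ |y-y_0|\leq H\}$. By \eqref{cbound} and Gronwall's inequality it contains $B(z,\delta/C)$. It is also contained in $B(z,C\delta)$. Indeed, one can move in $x$ to a point where $|c|=\beta$. If $\delta_0$ is small, some $|c_j|$ stays comparable to $\beta$ on the vertical segment of the box through that point. So one can follow $c_j\partial_y$ for a time $O(\delta)$, and then move in $x$ again. By (a), $|B(z,\delta)|\simeq\delta^nH$.

Take nonnegative bumps $\eta,\eta_1$ of integral one, supported in the unit balls of $\R^n$ and $\R$, and set
$$b_h(x,y)=\delta^{-n}h^{-1}\,\eta\Big(\frac{x-x_0}\delta\Big)\,\eta_1\Big(\frac{y-y_0}h\Big).$$
Let $a_{z,\delta}$ be the multiple of $b_H$ that has integral one with respect to $\mu$. By (b), $F(A)b_H$ is supported in $B=B(z,Cr)$. Since $\|b_H\|_2\simeq|B(z,\delta)|^{-1/2}$, (a) and the Cauchy--Schwarz inequality give (i).

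For (ii), let $h_*$ be the first of the numbers $H,2H,4H,\dots$ that is at least $\min\{(r/\delta)^QH,\frac14\}$. Write
$$b_H=b_{h_*}+\sum_{H\leq h<h_*}(b_h-b_{2h}),$$
where $h$ runs through that sequence. There are $O(\log(2r/\delta))$ terms. By (a),
$$\|F(A)b_{h_*}\|_{L^1(B)}^2\lesssim|B|\,\delta^{-n}h_*^{-1}\lesssim(r/\delta)^n.$$

Now let $u=F(A)(b_h-b_{2h})$ and $K=(\delta^nh)^{-1/2}$, so that $\|u\|_2\lesssim K$. We have $b_h-b_{2h}=\psi\partial_yg$, where $g$ is $\delta^{-n}$ times a fixed bump adapted to $\{|x-x_0|\leq\delta,\ |y-y_0|\leq2h\}$. Since $h\geq\delta\beta$, \eqref{cbound} gives
$$|X_jg|\lesssim\delta^{-n}\big(\delta^{-1}+(\beta+h)h^{-1}\big)\lesssim\delta^{-n-1}.$$
Hence $\|g\|_{(1)}\lesssim Kh/\delta$.

We apply Proposition \ref{comm} to
$$\omega=1-\psi+i(y-y_0)\psi.$$
This is a combination of three fixed slow functions with bounded coefficients, so the constant is uniform. Also $|\omega|\leq2h$ on the support of $g$. With $\lambda=r\sigma h/\delta\geq h$ we obtain
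$$\|\omega u\|_2\leq\|\omega(b_h-b_{2h})\|_2+\|[F(A),\omega]\psi\partial_yg\|_2\lesssim\lambda K.$$

We have $|\omega|\gtrsim|y-y_0|$ on the support of $\psi$, and $\omega=1$ elsewhere. For small $r$ the ball $B$ lies in the part of the chart where $|x-x_0|\lesssim r$. Therefore
$$\int_B(1+|\omega|/\lambda)^{-2}\,d\mu\lesssim\min(r,1)^n\lambda.$$
The Cauchy--Schwarz inequality now gives
$$\|u\|_{L^1(B)}^2\lesssim\min(r,1)^n\lambda K^2=\min(r,1)^n\,r\sigma\,\delta^{-d}\leq(r/\delta)^d.$$
For $r\geq1$ the last step uses $d\geq2$. Summing over $h$ proves Theorem \ref{key}.

It remains to prove Proposition \ref{comm}. Energy estimates alone would give $\|\hat F\|_1$ in place of $\|F\|_\infty$. The following local form of the transference principle removes this defect.

\begin{lem}\label{trans}
Let $C(t)$ be a strongly continuous family of operators on an inner product space, with $C(0)=I$ and $C(t+s)+C(t-s)=2C(t)C(s)$. Suppose $\|C(t)\|\leq K$ for $|t|\leq3r$. If $k$ is even, integrable and supported in $[-r,r]$, then
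$$\Big\|\int k(t)C(t)\,dt\Big\|\lesssim K^2\|\hat k\|_\infty.$$
\end{lem}

\begin{proof}
Let $v=\int k(s)C(s)f\,ds$. For $|t|\leq2r$, $C(t)v$ is the value at $t$ of the convolution of $k$ with $1_{[-3r,3r]}C(\cdot)f$. By Plancherel's theorem,
$$\int_{-2r}^{2r}\|C(t)v\|^2dt\leq6rK^2\|\hat k\|_\infty^2\|f\|^2.$$
Now average the identity $v=2C(t)C(t)v-C(2t)v$ over $|t|\leq r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{comm}]
On $C^\infty(M)$ define
$$\|w\|_*^2=\sigma^2\|w\|_2^2+\sum_i\|T_iw\|_{(-1)}^2.$$
By (c), $\|Vw\|_{(-1)}\lesssim\|w\|_*$ for every first order operator $V$.

Suppose that $w''+A^2w=g$ and $w'(0)=0$. We claim that, for $|t|\leq3r$,
\begin{equation}\label{energy}
\|w(t)\|_*\lesssim\|w(0)\|_*+r\sup_{|s|\leq3r}\Big(\sigma\|g(s)\|_{(-1)}+\sum_i\|T_ig(s)\|_{(-2)}\Big).
\end{equation}
Apply Duhamel's formula to $w$ and to $T_iw$. For $t>0$ this gives
\begin{gather*}
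\|w(t)\|_2\leq\|w(0)\|_2+\int_0^t\|g\|_{(-1)}\,ds,\\
\|T_iw(t)\|_{(-1)}\leq\|T_iw(0)\|_{(-1)}+\int_0^t\big\|T_ig+[L,T_i]w\big\|_{(-2)}\,ds.
\end{gather*}
The commutator $[L,T_i]$ is a sum of terms $DV$, with $D\in\CD^1$ and $V$ of first order. So $\|[L,T_i]w\|_{(-2)}\lesssim\|w\|_*$, and \eqref{energy} follows from Gronwall's inequality when $r\leq T$. In the tame case $[L,T_i]\in\CD^2$, so $\|[L,T_i]w\|_{(-2)}\lesssim\|w\|_2$. Inserting the first inequality in the second then gives \eqref{energy} for all $r$.

Put $S(t)=\cos tA$. By \eqref{energy} with $g=0$, $S(t)$ is uniformly bounded for $\|\cdot\|_*$ when $|t|\leq3r$. Next, $w=[S(t),\omega]f$ has zero Cauchy data and solves the equation with $g=-[L,\omega]S(t)f$. With $e_j=X_j\omega$ we have
$$[L,\omega]=\sum_j(X_j^*e_j-e_jX_j)\in\CD^1.$$
Since $\omega$ is slow, $Ve_j\in\CD^1$ for every first order operator $V$. It follows that
$$T_i[L,\omega]=\sum_j\big(X_j^*T_ie_j+[T_i,X_j^*]e_j-T_ie_jX_j\big)\in\CD^2.$$
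By (c) and \eqref{energy}, $\|[S(t),\omega]f\|_*\lesssim r\sigma\|f\|_2$ for $|t|\leq3r$.

On pairs $(w,f)$, normed by $(\|w\|_*^2+\|f\|_2^2)^{1/2}$, consider
$$C(t)(w,f)=\big(S(t)w+(r\sigma)^{-1}[S(t),\omega]f,\ S(t)f\big).$$
This family is conjugate to $S(t)\oplus S(t)$ by the map $(w,f)\mapsto(w+(r\sigma)^{-1}\omega f,f)$. So it satisfies the hypotheses of Lemma \ref{trans}, with $K\lesssim1$. Taking $\hat k=F$ we get
$$\|V[F(A),\omega]f\|_{(-1)}\lesssim r\sigma\|F\|_\infty\|f\|_2$$
for every first order $V$. The proposition is the adjoint of this estimate, applied to $\bar F$, $\bar\omega$ and $V^*$.
\end{proof}

\section{The boundedness of $U_\alpha(t)$ and $F(\sqrt L)$}

\subsection{Operators of Grushin type}

We first pass from the densities $a_{z,\delta}$ to arbitrary $L^1$ functions.

\begin{lem}\label{atoms}
There is $c>0$ such that, for $R\geq1$ and bounded $F$ supported in $[-3R,3R]$,
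$$\|F(A)\|_{1\to1}\leq2\sup_z\|F(A)a_{z,c/R}\|_1.$$
\end{lem}

\begin{proof}
The norm on the left is finite and equals $\sup_z\|F(A)\delta_z\|_1$. Choose $\Phi$ as in (d) with $\Phi=1$ on $[-3,3]$. Then $F(A)=F(A)\Phi(\sqrt L/R)$. By (d), $\|\Phi(\sqrt L/R)(\delta_z-a_{z,c/R})\|_1\leq\frac12$ if $c$ is small. Hence
$$\|F(A)\delta_z\|_1\leq\|F(A)a_{z,c/R}\|_1+\tfrac12\|F(A)\|_{1\to1},$$
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gru}]
Let $m$ range over a bounded set of smooth functions supported in $[\frac12,2]$, and let $R\geq1$ and $|t|\leq T$. We show that
\begin{equation}\label{dyadic}
\|e^{it\sqrt L}m(\sqrt L/R)\|_{1\to1}\leq C_{\epsilon,T}(1+|t|R)^{d/2+\epsilon}.
\end{equation}
This operator is $F(A)$ with $F(\lambda)=e^{it|\lambda|}\tilde m(\lambda/R)$. Here $\tilde m$ is even, supported in $\frac12\leq|\lambda|\leq3$, and has uniformly bounded derivatives. Hence $\hat F(\tau)=O\big(R(1+R||\tau|-|t||)^{-N}\big)$ for all $N$. Put $r=4(|t|+1/R)$. A dyadic decomposition of $\hat F$ gives
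$$F=\sum_{l\geq0}F_l,\qquad F_l\in\CB_{2^lr},\qquad\|F_0\|_\infty\lesssim1,\qquad\|F_l\|_\infty\lesssim(2^lrR)^{-N}\quad(l\geq1).$$
Apply Lemma \ref{atoms}, then Theorem \ref{key}(ii) to $F_0$ and Theorem \ref{key}(i) to the other terms. This proves \eqref{dyadic}.

By interpolation with $L^2$ and duality, the $L^p$ norm of the operator in \eqref{dyadic} is $O\big((1+|t|R)^{(d+2\epsilon)|1/p-1/2|}\big)$. Decompose $U_\alpha(t)$ dyadically in the spectral variable. The part where $\sqrt L\leq2$ involves finitely many eigenfunctions and is harmless. The pieces with $|t|R\geq1$ are summable when $\alpha>d|\frac1p-\frac12|$. On the remaining pieces we subtract $1$ from the multiplier. What is left has norm $O(|t|R)$ by (d), and the sum of the cutoffs is also bounded by (d). The same argument, with $\alpha=1$, applies to $\frac{\sin t\sqrt L}{t\sqrt L}$. This proves (i).

Now let $L$ be tame, let $s>d/2$, and let $m\in C^s$ be supported in $[\frac14,4]$. After splitting and rescaling we may assume the support is in $[\frac12,2]$. Then $m(\sqrt L/R)=F(A)$, where $F$ is even, supported in $[-3R,3R]$, and $\|F(R\,\cdot)\|_{C^s}\lesssim\|m\|_{C^s}$. So $F=\sum_{l\geq0}F_l$, with $F_l\in\CB_{2^l/R}$ and $\|F_l\|_\infty\lesssim2^{-ls}\|m\|_{C^s}$. Lemma \ref{atoms} and Theorem \ref{key}(ii) give
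\begin{equation}\label{L1}
\sup_{R>0}\|m(\sqrt L/R)\|_{1\to1}\lesssim\|m\|_{C^s}.
\end{equation}
(For bounded $R$ only finitely many eigenfunctions occur.) In particular \eqref{dyadic} holds uniformly in $t\in\R$.

To obtain \eqref{MH}, write $m=\sum_lm_l$, with the $m_l$ supported in $[\frac14,4]$ and $\|m_l\|_{C^{s'}}\lesssim2^{l(s'-s)}\|m\|_{C^s}$ for each $s'\geq0$. Apply H\"older's inequality between \eqref{L1}, taken with an order in $(d/2,s)$, and (d). For small $\epsilon>0$ the sum in $l$ converges, and
$$\big\|(1+R\varrho(\cdot,z))^\epsilon m(\sqrt L/R)\delta_z\big\|_1\lesssim\|m\|_{C^s}.$$
Also $\|m(\sqrt L/R)(\delta_z-\delta_{z'})\|_1\lesssim R\varrho(z,z')\|m\|_{C^s}$, by \eqref{L1} and (d). The sum of $\min\{R\varrho,(R\varrho)^{-\epsilon}\}$ over dyadic $R$ is bounded. So the kernel of a multiplier as in \eqref{MH} satisfies H\"ormander's integral condition. Calder\'on--Zygmund theory \cite{CW1} and duality complete the proof.
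\end{proof}

\subsection{Surfaces}

To prove Theorem \ref{surf} we check that every sub-Laplacian on a surface is of Grushin type. At a given point some $X_j$ is nonzero, and we choose coordinates with $X_j=\partial_x$. The vector fields $V$ for which $(Vy)(x,0)$ vanishes to infinite order at $x=0$ form a Lie algebra. This algebra does not span the tangent plane at the origin. By H\"ormander's condition, some $X_i$ does not belong to it. Then $(X_iy)(x,0)\neq0$ for $0<|x|\leq2a$, if $a$ is small. So $L$ is elliptic for $a\leq|x|\leq2a$ and small $|y|$. Rescaling the coordinates gives (G1) and (G2), and Theorem \ref{surf} follows.

On a generic almost-Riemannian surface without tangency points, the horizontal fields are locally generated by $\partial_x,\partial_y$ or by $\partial_x,x\partial_y$. So $L$ is tame, and the positive half of Theorem \ref{ars} follows from Theorem \ref{gru}(ii).

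\section{The unboundedness of $U_\alpha(t)$ and $F(\sqrt L)$}

By duality we may assume $1\leq p\leq2$. Both constructions use the following remark. Suppose that $\|f\|_2\simeq\|g\|_2$ and $\|Sf-g\|_2\leq\frac12\|g\|_2$. Then $|\langle Sf,g\rangle|\geq\frac12\|g\|_2^2$, and H\"older's inequality gives
\begin{equation}\label{test}
\|S\|_{p\to p}\gtrsim\Big(\frac{\|g\|_2^2}{\|f\|_1\|g\|_\infty}\Big)^{\frac2p-1}.
\end{equation}

\subsection{Dimensions three and higher}

Fix an integer $J\geq3s+1$. Exponents written $C$ depend only on $J$ and may change from line to line. Put $z=x_1+ix_2$, let $p_1,\dots,p_J$ be the $J$-th roots of unity, and let
$$P(z)=|1-z^J|^2-1.$$
The set $\{P<0\}$ consists of $J$ petals $D_j\ni p_j$. Their boundaries meet at the origin, so $\Gamma=\{P=0\}$ is compact and connected.

Each point of $\Gamma$ is the centre of a holomorphic coordinate disc in which $\log(1+P)=\operatorname{Re}\zeta^k$, with $k=1$ or $k=J$. In such a disc $|P|$ is nondecreasing along rays from the centre. Let $U$ be a finite union of these discs which covers $\Gamma$ and whose closure avoids the $p_j$. Let $U'\Subset U$ be a neighbourhood of $\Gamma$. On $U$ we have
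$$|\nabla P|=2J|z|^{J-1}|1-z^J|\gtrsim|P|.$$

For a large parameter $\kappa$ put
$$h=\tfrac12\kappa P^2,\qquad w=e^{-2h},\qquad W=|\nabla h|^2-\Delta h,\qquad\alpha_j=\nabla\arg(z-p_j).$$
Let $H(\theta)=-(\nabla+i\theta\cdot\alpha)^2+W$ on $U$, with Dirichlet conditions, where $\theta\cdot\alpha=\sum_j\theta_j\alpha_j$. For $\theta\in\R^J$ and $\psi=e^{-h}v$, integration by parts gives
\begin{equation}\label{form}
\langle H(\theta)\psi,\psi\rangle=\int_U|\nabla v+iv\,\theta\cdot\alpha|^2w.
\end{equation}

\begin{lem}\label{band}
There is $\delta=\kappa^{-C}$ such that, for real $|\theta|\leq\delta$, $H(\theta)$ has an eigenvalue $E(\theta)\in[0,1]$ and an eigenfunction $\psi_\theta$, with $\|\psi_\theta\|_2\simeq1$, satisfying

(i) $|\partial_\theta^\nu E|+\|\partial_\theta^\nu\psi_\theta\|_{C^2(U')}\lesssim_\nu\kappa^{C(1+|\nu|)}$;

(ii) $\|P^m\psi_\theta\|_2+\|P^m\nabla\psi_\theta\|_2\lesssim_m\kappa^{1-m/4}$ for every $m\geq0$;

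(iii) the Hessian of $E$ is at least $\kappa^{-C}I$.
\end{lem}

\begin{proof}
We begin with the Poincar\'e inequality
\begin{equation}\label{poinc}
\int_U|v-v_0|^2w\lesssim\kappa^2\int_U|\nabla v|^2w,
\end{equation}
where $v_0$ is the $w$-mean of $v$. Let $\rho=\kappa^{-1/2}$. In one of the discs, $w(\zeta)\leq w(\tau\zeta)$ for $0\leq\tau\leq1$. Integrating along rays gives
$$\int|v(\zeta)-v(\rho\zeta)|^2w(\zeta)\,d\zeta\lesssim\rho^{-1}\int|\nabla v|^2w.$$
On the disc contracted by the factor $\rho$ we have $w\simeq1$, and the ordinary Poincar\'e inequality applies. So a weighted Poincar\'e inequality holds on each disc, with constant $O(\kappa^{1/2})$. Two discs that share a point of $\Gamma$ overlap in a set of $w$-measure $\gtrsim\kappa^{-1}$. Since $\Gamma$ is connected, \eqref{poinc} follows.

By \eqref{form} and \eqref{poinc}, the second eigenvalue of $H(0)$ is at least $c\kappa^{-2}$. The first is $O(\kappa^{-\infty})$, as one sees by taking for $v$ a cutoff equal to one near $\Gamma$. On the circle of radius $c\kappa^{-2}/2$ about zero, the resolvent of $H(0)$ maps $L^2$ to $H_0^1$ with norm at most $\kappa^C$. The map $H(\theta)-H(0):H^1_0\to L^2$ has norm $O(|\theta|)$. So for complex $|\theta|\leq\kappa^{-C}$ the Riesz projection $\Pi(\theta)$ of this circle is holomorphic, has rank one, and satisfies $\|\Pi(\theta)-\Pi(0)\|\leq\frac12$.

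Let $\psi_0$ be the normalised ground state of $H(0)$. Put $\psi_\theta=\Pi(\theta)\psi_0$, and let $E(\theta)$ be its eigenvalue. Interior elliptic estimates and Cauchy's inequalities give (i). From now on $\theta$ is real.

For (ii) we use Agmon's identity \cite{Ag} with $\varphi=\kappa^{1/2}P^2$:
$$\|(\nabla+i\theta\cdot\alpha)(e^\varphi\psi_\theta)\|_2^2+\int_U(W-E-|\nabla\varphi|^2)e^{2\varphi}|\psi_\theta|^2=0.$$
Since $|\nabla P|\gtrsim|P|$, we have $W-E-|\nabla\varphi|^2\geq c\kappa^2P^4-O(\kappa)$. This is at least one except on a set where $\varphi=O(1)$. Hence $\|e^\varphi\psi_\theta\|_2+\|e^\varphi\nabla\psi_\theta\|_2\lesssim\kappa$, and (ii) follows.

Next we show that $E(\theta)\geq\kappa^{-C}|\theta|^2$ for $|\theta|\leq\kappa^{-C}$. We may assume $E(\theta)\leq|\theta|^2$. Write the normalised eigenfunction as $e^{-h}v$. By \eqref{form} and \eqref{poinc}, $\int|v-v_0|^2w\leq\kappa^C|\theta|^2$. In particular $|v_0|\gtrsim1$.

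Let $\chi_j$ be a smooth function of $P/\rho$ on $D_j$ which vanishes near $\partial D_j$ and equals one where $P\leq-\rho$. Extend it by zero, and let $Z_j=\nabla^\perp\chi_j$. This field is divergence free, has size $O(\rho^{-1})$, and is supported where $w\simeq1$. Also $\int\alpha_i\cdot Z_j=\pm2\pi\delta_{ij}$. Integrating $\nabla v+iv\,\theta\cdot\alpha$ against $Z_j$ gives
$$|v_0|\,|\theta_j|\leq\kappa^C\big(E(\theta)^{1/2}+|\theta|^2\big),$$
which proves the lower bound.

Finally, $E$ is even by complex conjugation, and $E(0)=O(\kappa^{-\infty})$. So Taylor's formula and (i) give (iii) at $\theta=0$, and then on a ball of radius $\delta=\kappa^{-C}$.
\end{proof}

Let $b$ be a bump adapted to $|\theta|\leq\delta$, with $\|b\|_2=1$. For $\sigma\in\R$, $z\in U'$ and $\vt\in\R^J$ put
$$\Psi(\sigma,z,\vt)=\int b(\theta)\,e^{i\theta\cdot\vt-i\sigma E(\theta)}\psi_\theta(z)\,d\theta.$$
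Then, for every $N$,
\begin{equation}\label{disp}
|\Psi|\leq\kappa^C|\sigma|^{-J/2},\qquad|\Psi|\lesssim_N\kappa^C\Big(1+\frac{|\vt|}{\kappa^C(1+|\sigma|)}\Big)^{-N}.
\end{equation}
The second bound follows from (i) by integration by parts, and it also holds for derivatives of order at most two. For the first, let $\theta_*$ minimise $E(\theta)-\theta\cdot\vt/\sigma$ on the ball $|\theta|\leq\delta$. By (iii), the gradient of the phase is at least $\kappa^{-C}|\sigma||\theta-\theta_*|$ in size. Now integrate by parts $J+1$ times outside $|\theta-\theta_*|\leq|\sigma|^{-1/2}$.

Let $\Theta(z)$ be the set of $\vt\in\R^J$ such that each $\vt_j$ is a value of $\arg(z-p_j)$. This is a translate of $2\pi\Z^J$, so Parseval's identity gives
\begin{equation}\label{pars}
\sum_{\vt\in\Theta(z)}|\Psi(\sigma,z,\vt)|^2=\int|b(\theta)|^2|\psi_\theta(z)|^2d\theta.
\end{equation}
Along each local branch $\vt(z)$, the function $\Psi(\sigma,z,\vt(z))$ solves $i\partial_\sigma\Psi=(-\Delta+W)\Psi$.

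We now build a model operator on $\R^n\times\R$, writing $x=(z,x')$. Let $\Lambda=\kappa^q$, where the integer $q=q(J)$ is so large that $\kappa^2$ and the factors $\kappa^C$ arising from \eqref{disp} are at most $\Lambda^{1/2}$. Let $\xi_j=\Lambda^{3j+2}$ for $1\leq j\leq J$. For a large integer $m$ put
$$\beta=(1-(-P)^m)\,\xi\cdot\alpha,\qquad(c_1,c_2)=\nabla h,\qquad c_3=\Lambda-\frac{\Delta h}{2\Lambda}.$$
The factor $1-(-P)^m$ is divisible by $1+P=\prod_j|z-p_j|^2$. Hence $\beta_1,\beta_2,c_1,c_2,c_3$ are all polynomials in $x_1,x_2,\kappa,\kappa^{-1}$. Let $-\CL$ be the sum of the squares of the vector fields
\begin{equation}\label{model}
\partial_{x_i}+\beta_i\partial_y\ \ (i=1,2),\qquad\partial_{x_i}\ \ (2<i\leq n),\qquad c_i\partial_y\ \ (i=1,2,3).
\end{equation}

Choose $\chi_1\in C_c^\infty(U')$ equal to one near $\Gamma$. Choose a cutoff $\chi_0$ supported in the unit ball and equal to one near $0$. Let $e(x',y)$ be the $L^2$ normalised multiple of $e^{iy}e_0(x'/\Lambda,y/\Lambda^4)$, where $e_0$ is a fixed bump in the unit ball. Define
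$$v(\sigma,x,y)=\chi_1(z)\sum_{\vt\in\Theta(z)}\chi_0(\vt/\Lambda^2)\,\Psi(\sigma,z,\vt)\,e(x',y-\xi\cdot\vt).$$
If $k\in\Z^J$ is nonzero and $|k|\leq\Lambda^2$, then $|\xi\cdot k|\geq\Lambda^5/2$. So the terms of this sum have disjoint supports.

Fix $t\neq0$, on which implicit constants may now depend, and let $|\sigma|\leq|t|\Lambda$. By \eqref{disp}, \eqref{pars} and Lemma \ref{band},
\begin{equation}\label{vnorms}
\|v\|_2\simeq1,\qquad\|\partial_\sigma v\|_2+\|\partial_\sigma^2v\|_2\lesssim1,\qquad\|v(0)\|_1\|v(\sigma)\|_\infty\lesssim\Lambda^{1/2}|\sigma|^{-J/2}.
\end{equation}
We claim that, in $L^2$,
\begin{equation}\label{approx}
\CL v=\Lambda^2v+i\partial_\sigma v+O(\Lambda^{-3/2}).
\end{equation}

If $\beta$ were equal to $\xi\cdot\alpha$, the first two fields in \eqref{model} would annihilate $e(x',y-\xi\cdot\vt(z))$. The difference $\beta-\xi\cdot\alpha$ contains the factor $P^m$. By Lemma \ref{band}(ii) and Parseval's identity, it contributes $O(|\xi|^2\kappa^{1-(m-1)/4})$. We fix $m$ so that this is $O(\Lambda^{-2})$. Next,
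$$c_1^2+c_2^2+c_3^2=\Lambda^2+W+O(\kappa^2\Lambda^{-2})\quad\text{on }U,$$
while $-\partial_y^2e=e+O(\Lambda^{-4})$ and $\Delta_{x'}e=O(\Lambda^{-2})$ in $L^2$. Terms in which $\chi_1$ or $\chi_0$ is differentiated are $O(\Lambda^{-\infty})$, by Lemma \ref{band}(ii) and \eqref{disp}. The equation for $\Psi$ now gives \eqref{approx}.

\begin{proof}[Proof of Theorem \ref{three}]
We place all the models inside one operator by letting $y^{-1}$ play the role of $\kappa$. In \eqref{model} replace each of the five coefficients $\beta_i$, $c_i$, say $f(x,\kappa)$, by
$$y^{2q(N-1)}f(y^{-2q}x,\,y^{-1}).$$
For large $N$ these are polynomials in $(x,y)$ divisible by $y^2$. Add the field $|x|^{2N+2}\partial_y$. Bracketing it $2N+2$ times with the first field gives a nonzero multiple of $\partial_y$ at the origin. So H\"ormander's condition holds near the origin.

Transfer a small neighbourhood of the origin to $M$, with Lebesgue measure. Multiply the fields by a cutoff $\chi_2$ equal to one near the origin, and add fields $(1-\chi_2)V_i$, where the $V_i$ span $TM$. This defines $L$, independently of $t$.

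Given a large $\kappa$, put $\ell=\Lambda^{-2}$ and introduce coordinates by $x=\ell\bar x$, $y=\kappa^{-1}+\ell^N\bar y$. Regard $v$ as a function of $(\bar x,\bar y)$. Its support, where $|\bar x|\lesssim\Lambda$ and $|\bar y|\lesssim\Lambda^{3J+4}$, shrinks to the origin of $M$ as $\kappa\to\infty$. After multiplication by $\ell$, our fields take the form \eqref{model} with $f$ replaced by
$$\lambda^{2q(N-1)}f(\lambda^{-2q}\bar x,\,\kappa/\lambda),\qquad\lambda=1+\kappa\ell^N\bar y.$$
On the support of $v$ this differs from $f$ by $O(\Lambda^C\ell^N)$ in $C^1$. The added field becomes $O(\ell^2)\partial_{\bar y}$. The derivatives of $v$ up to order two are $O(\Lambda^C)$ in $L^2$. Since $C$ does not depend on $N$, we can fix $N$ so that \eqref{approx} holds with $\ell^2L$ in place of $\CL$.

Put $R=\Lambda^3$ and $u(\tau)=e^{-iR\tau}v(\Lambda\tau/2)$, multiplied by a constant so that $\|u\|_{L^2(M)}\simeq1$. Let $u_0=u(0)$. For $|\tau|\leq2|t|$, \eqref{vnorms} and \eqref{approx} give, in $L^2$,
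$$(\partial_\tau^2+L)u=o(R),\qquad\partial_\tau u=-iRu+o(R),\qquad(L-R^2)u_0=o(R^2).$$
The last relation shows that $(\sqrt L-R)u_0=o(R)$ and $\chi(\sqrt L/R)u_0=u_0+o(1)$. Duhamel's formula for $\partial_\tau u$ then yields
$$u(\tau)=e^{-i\tau\sqrt L}u_0+o(1).$$
By \eqref{vnorms}, $\|u_0\|_1\|u(\tau)\|_\infty\lesssim\Lambda^{-(J-1)/2}$ for $|t|\leq|\tau|\leq2|t|$. In particular,
$$\langle u(t),u(-t)\rangle=\langle u(2t),u_0\rangle+o(1)=o(1).$$
So $g=(u(-t)-u(t))/2i$ has $\|g\|_2\simeq1$, and \eqref{test} gives
$$\|\sin(t\sqrt L)\,\chi(\sqrt L/R)\|_{p\to p}\gtrsim\Lambda^{(J-1)(\frac1p-\frac12)}\geq R^{s(\frac1p-\frac12)}.$$

If $U_\alpha(t)$ is bounded on $L^p$, so is its complex conjugate $U_\alpha(-t)$, and by (d) the left side is $O(R^\alpha)$. If $\frac{\sin t\sqrt L}{\sqrt L}$ is bounded, the left side is $O(R)$. This proves both assertions.
\end{proof}

\subsection{Tangency points}

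It remains to prove the last assertion of Theorem \ref{ars}. Multiplying $L$ by a constant and rescaling the coordinates, we may assume that
$$X=\partial_x,\qquad Y=(y+x^2\psi(x))e^{\phi}\partial_y,\qquad\psi(0)=\tfrac12,\quad\phi(0,0)=0.$$
For small $y>0$ put $\ve=\sqrt y$ and $\zeta=x/\ve$, and consider the region $|\zeta|\leq1$. There
$$X=\ve^{-1}\partial_\zeta,\qquad Y=\tfrac12\gamma\,(\ve\partial_\ve-\zeta\partial_\zeta).$$
Here $\gamma=\gamma_0+\ve\gamma_1+\cdots$ is smooth in $(\zeta,\ve)$, with $\gamma_0=1+\zeta^2/2$ and $\gamma_1$ odd. Also
$$-L=X^2+Y^2+(\operatorname{div}X)X+(\operatorname{div}Y)Y,\qquad\operatorname{div}Y=1+O(\ve).$$

\begin{lem}\label{beam}
For every $K\geq2$ there are smooth functions $\Phi=S+iI$, with $S,I$ real, and $a$ on this region such that
\begin{gather*}
(X\Phi)^2+(Y\Phi)^2=1+O(\ve^K),\\
2(X\Phi\,Xa+Y\Phi\,Ya)-aL\Phi=O(\ve)a,\qquad La=O(\ve^{-2})a,\qquad|a|\simeq y^{-5/8}.
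\end{gather*}
The function $(\Phi-\log y)/\ve$ is smooth up to $\ve=0$. There is a smooth $\zeta_*(\ve)=O(\ve)$ such that $I-I_*\simeq\ve(\zeta-\zeta_*)^2$, where $I_*(y)=O(\ve^K)$.
\end{lem}

\begin{proof}
We try $\Phi=\log y+\sum_{0\leq j<K}\ve^{j+1}\varphi_j(\zeta)$. Then
$$X\Phi=\sum_j\ve^j\varphi_j',\qquad Y\Phi=\gamma\Big(1+\frac12\sum_{j\geq1}\ve^j(j\varphi_{j-1}-\zeta\varphi_{j-1}')\Big).$$
At order $\ve^0$ the first equation is solved by $\varphi_0'=i\zeta(1+\zeta^2/4)^{1/2}$. At order $\ve^j$ it reads
$$2\varphi_0'\varphi_j'+\gamma_0^2(j\varphi_{j-1}-\zeta\varphi_{j-1}')=h_j,$$
where $h_j$ is determined by $\varphi_0,\dots,\varphi_{j-2}$ and $\varphi_{j-1}'$. We choose $\varphi_{j-1}(0)$ so that this holds at $\zeta=0$, and then divide by $\varphi_0'$ to find $\varphi_j'$. As $h_1=-2\gamma_0\gamma_1$ is odd, we get $\varphi_0(0)=0$ and $\varphi_1''(0)=\frac14$.

Next we try $a=y^\nu\exp(i/\ve+\vt_0(\zeta)+\ve\vt_1(\zeta))$. At order $\ve^{-1}$ the second equation reads
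$$2\varphi_0'\vt_0'-i\gamma_0^2+\varphi_0''=0.$$
It has a smooth even solution because $\varphi_0''(0)=i$. At order $\ve^0$ the equation prescribes $2\varphi_0'\vt_1'$, and it is solvable provided it holds at $\zeta=0$. There it reduces to $2\nu+\varphi_1''(0)+1=0$, so $\nu=-\frac58$. The bound on $La$ is immediate.

Since $\operatorname{Im}\varphi_0''\simeq1$, for small fixed $y$ the function $I$ has a nondegenerate minimum $I_*(y)$ at a point $\zeta_*=O(\ve)$. The imaginary part of the first equation is $XS\,XI+YS\,YI=O(\ve^K)$. At the minimum $XI=0$, $YS\simeq1$ and $YI=\gamma yI_*'(y)$. So $yI_*'=O(y^{K/2})$. As $I_*\to0$ when $y\to0$, we conclude that $I_*=O(\ve^K)$.
\end{proof}

Fix a small $\delta>0$ and take $K\geq4/\delta$. Let $b\geq0$ be a bump supported in $[1,1+\delta/2]$. For large $R$ put $y_0=R^{-1+2\delta}$, $S_0=\log y_0$ and $2T=(1-4\delta)\log R$. The entire function
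$$\Psi_t(\xi)=\int b(\lambda/R)\,e^{i\lambda(\xi-S_0)-it\lambda^2/R}\,d\lambda$$
satisfies $iR\,\partial_t\Psi_t=-\Psi_t''$. Let $0\leq t\leq T$ and $I\geq-1/R$. Van der Corput's lemma and integration by parts give
\begin{equation}\label{psi}
|\Psi_t^{(k)}(S+iI)|\lesssim R^{k+1}e^{-RI/2}(1+Rt)^{-1/2}\Big(1+\frac{R|S-S_0|}{1+Rt}\Big)^{-2}.
\end{equation}
Moreover these functions are $O(R^{-\infty})$ unless
\begin{equation}\label{window}
|S-S_0-2t|\leq\delta\log R.
\end{equation}

Let $u(t)=\chi_R\,a\,\Psi_t(\Phi)$. Here $\chi_R$ is a smooth cutoff supported in $\{|\zeta|\leq1,\ \frac14R^{-1+\delta}\leq y\leq4R^{-\delta}\}$ and equal to one on $\{|\zeta|\leq\frac12,\ \frac12R^{-1+\delta}\leq y\leq2R^{-\delta}\}$. On its support $I_*=O(R^{-2})$. Where $\chi_R\neq1$, either \eqref{window} fails or $RI\gtrsim R^{1/2}$. So derivatives of $\chi_R$ contribute only $O(R^{-\infty})$.

We use $(S,\zeta)$ as coordinates. Then $y\simeq e^S$ and $d\mu\simeq y^{3/2}dS\,d\zeta$. For fixed $S$ we have $\int e^{-cRI}d\zeta\lesssim R^{-1/2}y^{-1/4}$, and the set where $|I|\leq c/R$ has length $\gtrsim R^{-1/2}y^{-1/4}$. Hence \eqref{psi} gives
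$$\|\chi_R\,a\,\Psi_t^{(k)}(\Phi)\|_2\lesssim R^{k+1/4}.$$
Also $|\Psi_0(\Phi)|\gtrsim R$ where $|S-S_0|,|I|\leq c/R$, so $\|u(0)\|_2\simeq R^{1/4}$. By Lemma \ref{beam},
$$(L-iR\partial_t)\big(a\Psi_t(\Phi)\big)=a\big[O(\ve^K)\Psi_t''+O(\ve)\Psi_t'+O(\ve^{-2})\Psi_t\big].$$
Therefore $\|(L-iR\partial_t)u\|_2\lesssim R^{5/4-\delta/2}$, and Duhamel's formula gives
$$\|u(T)-e^{-iTL/R}u(0)\|_2\lesssim R^{1/4-\delta/2}\log R.$$
In particular $\|u(T)\|_2\simeq R^{1/4}$. The same bounds give $\|Lu(0)\|_2\lesssim R^2\|u(0)\|_2$. So if $C$ is a large constant and $\chi_0$ is a cutoff equal to one near zero, the multiplier
$$F(\lambda)=e^{-iT\lambda^2/R}\chi_0(\lambda/CR)$$
satisfies $\|F(\sqrt L)u(0)-u(T)\|_2\leq\frac12\|u(T)\|_2$.

By \eqref{window}, up to negligible errors $u(0)$ lives where $y\lesssim y_0R^\delta$, and $u(T)$ lives where $y\gtrsim y_0R^{1-5\delta}$. From \eqref{psi} we get
$$\|u(0)\|_1\lesssim R^{-1/2}(y_0R^\delta)^{5/8},\qquad\|u(T)\|_\infty\lesssim R^{1/2}(y_0R^{1-5\delta})^{-5/8}.$$
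Now \eqref{test} yields
$$\|F(\sqrt L)\|_{p\to p}\gtrsim R^{(\frac98-4\delta)(\frac2p-1)}.$$
The right side of \eqref{MH} is $O((R\log R)^s)$ for this $F$. Letting $R\to\infty$ and then $\delta\to0$, we find $s\geq\frac94(\frac1p-\frac12)$. As $p\to1$ this bound tends to $\frac98>1$, which completes the proof of Theorem \ref{ars}.

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \textit{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton Univ. Press (1982).

\bibitem{ABS} A. Agrachev, U. Boscain and M. Sigalotti, \textit{A Gauss--Bonnet-like formula on two-dimensional almost-Riemannian manifolds}, Discrete Contin. Dyn. Syst. 20 (2008), 801--822.

\bibitem{CCM} V. Casarino, P. Ciatti and A. Martini, \textit{From refined estimates for spherical harmonics to a sharp multiplier theorem on the Grushin sphere}, Adv. Math. 350 (2019), 816--859.

\bibitem{CW1} R. Coifman and G. Weiss, \textit{Analyse harmonique non-commutative sur certains espaces homog\`enes}, Lecture Notes in Math. 242, Springer (1971).

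\bibitem{CW2} R. Coifman and G. Weiss, \textit{Transference methods in analysis}, CBMS Regional Conf. Ser. 31, Amer. Math. Soc. (1977).

\bibitem{DM} G. M. Dall'Ara and A. Martini, \textit{An optimal multiplier theorem for Grushin operators in the plane, I and II}, arXiv:2107.12015 and arXiv:2110.05079.

\bibitem{DOS} X. T. Duong, E. M. Ouhabaz and A. Sikora, \textit{Plancherel-type estimates and sharp spectral multipliers}, J. Funct. Anal. 196 (2002), 443--485.

\bibitem{Ha} M. Haase, \textit{The group reduction for bounded cosine functions on UMD spaces}, arXiv:0709.2891.

\bibitem{HY} Z. Han and Z. Yang, \textit{A sharp spectral multiplier theorem on the Engel group}, arXiv:2610.08976.

\bibitem{JS} D. Jerison and A. S\'anchez-Calle, \textit{Estimates for the heat kernel for a sum of squares of vector fields}, Indiana Univ. Math. J. 35 (1986), 835--854.

\bibitem{JT} K. Jotsaroop and S. Thangavelu, \textit{$L^p$ estimates for the wave equation associated to the Grushin operator}, arXiv:1202.2271.

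\bibitem{dL} K. de Leeuw, \textit{On $L_p$ multipliers}, Ann. of Math. 81 (1965), 364--379.

\bibitem{Le} C. Letrouit, \textit{Subelliptic wave equations are never observable}, Anal. PDE 16 (2023), 643--678.

\bibitem{MM1} A. Martini and D. M\"uller, \textit{A sharp multiplier theorem for Grushin operators in arbitrary dimensions}, Rev. Mat. Iberoam. 30 (2014), 1265--1280.

\bibitem{MM2} A. Martini and D. M\"uller, \textit{An FIO-based approach to $L^p$-bounds for the wave equation on $2$-step Carnot groups: the case of M\'etivier groups}, arXiv:2406.04315.

\bibitem{MMN} A. Martini, D. M\"uller and S. Nicolussi Golo, \textit{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. 25 (2023), 785--843.

\bibitem{MSi} A. Martini and A. Sikora, \textit{Weighted Plancherel estimates and sharp spectral multipliers for the Grushin operators}, Math. Res. Lett. 19 (2012), 1075--1088.

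\bibitem{Me} R. Meyer, \textit{$L^p$-estimates for the wave equation associated to the Grushin operator}, arXiv:0709.2188.

\bibitem{Mi} A. Miyachi, \textit{On some estimates for the wave equation in $L^p$ and $H^p$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980), 331--354.

\bibitem{MSe} D. M\"uller and A. Seeger, \textit{Sharp $L^p$ bounds for the wave equation on groups of Heisenberg type}, Anal. PDE 8 (2015), 1051--1100.

\bibitem{MSt} D. M\"uller and E. M. Stein, \textit{$L^p$-estimates for the wave equation on the Heisenberg group}, Rev. Mat. Iberoam. 15 (1999), 297--334.

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \textit{Balls and metrics defined by vector fields I}, Acta Math. 155 (1985), 103--147.

\bibitem{Pe} J. Peral, \textit{$L^p$ estimates for the wave equation}, J. Funct. Anal. 36 (1980), 114--145.

\bibitem{Ra} J. Ralston, \textit{Gaussian beams and the propagation of singularities}, MAA Stud. Math. 23 (1982), 206--248.

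\bibitem{RS} L. P. Rothschild and E. M. Stein, \textit{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976), 247--320.

\bibitem{SSS} A. Seeger, C. D. Sogge and E. M. Stein, \textit{Regularity properties of Fourier integral operators}, Ann. of Math. 134 (1991), 231--251.

\bibitem{Si} A. Sikora, \textit{Riesz transform, Gaussian bounds and the method of wave equation}, Math. Z. 247 (2004), 643--662.

\bibitem{Wi} E. Witten, \textit{Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982), 661--692.

\end{thebibliography}
\end{document}
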